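\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\FA}{\ensuremath{(\mathrm{FA})}}
\newcommand{\FW}{\ensuremath{(\mathrm{FW})}}
\newcommand{\FWn}{\ensuremath{(\mathrm{FW}_n)}}
\newcommand{\FR}{\ensuremath{(\mathrm{F}\mathbb{R})}}
\newcommand{\PT}{\ensuremath{(\mathrm{T})}}

\title{Splittings, relative ends, and the arithmetical hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

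\begin{abstract}
A finitely generated group satisfies \FA{} if it does not split, and \FW{} if each of its Schreier graphs has at most one end. We prove that both properties are $\Pi^0_2$-complete for finite presentations, even of torsion-free hyperbolic groups. So, unlike Kazhdan's property \PT{}, they are not semi-decidable. It follows that the Jaco--Oertel algorithm has no analogue for finitely presented groups, which settles a problem of Bartholomew and Dunwoody. The proof attaches to every computable real number $\alpha>0$ a finitely presented group that splits if $\alpha$ is rational and satisfies \FW{} otherwise.
\end{abstract}

\tableofcontents

\section{Introduction}

A theorem of Jaco and Oertel \cite{JO84} allows one to decide whether a closed orientable irreducible $3$-manifold is Haken, or equivalently whether its fundamental group splits as a non-trivial amalgamated product or as an HNN extension. From a triangulation, their algorithm computes a finite list of normal surfaces, which contains an incompressible surface as soon as there is one in the manifold.

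In \cite{BD12}, Bartholomew and Dunwoody report on a long-term project to do the same for finitely presented groups, with tracks in a presentation complex in place of normal surfaces. They ask whether tracks provide an algorithm detecting splittings, and they raise the possibility of a finite list of decompositions containing a non-trivial one whenever the group splits. Given a solution to the word problem and in the absence of $2$-torsion, Touikan \cite{Tou18} computes such a list for geometric $\kappa$-acylindrical splittings.

Some undecidability is unavoidable here, since $G \ast G$ splits exactly when $G$ is non-trivial. Belegradek and Osin \cite{BO08} showed that Serre's property \FA{}, i.e.\ the absence of splitting, remains undecidable among hyperbolic groups. But this is no obstacle to computing a finite list, as the difficulty might lie only in recognising the non-trivial members of the list, which is an instance of the membership problem. It also leaves open whether \FA{} is \emph{semi-decidable}, i.e.\ whether some algorithm halts exactly on the finite presentations of the groups that satisfy it. For comparison, Kazhdan's property \PT{} is undecidable for the same reasons, and yet it is semi-decidable by a theorem of Ozawa \cite{Oza16}.

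The same question arises for relative ends. A subgroup $H \leq G$ has \emph{codimension one} if the Schreier graph $\mathrm{Sch}(G,H)$ has at least two ends. According to \cite{Sag95,Ger98,NR98}, a finitely generated group has no such subgroup if and only if it satisfies \FW{}, i.e.\ all its actions on median graphs (or CAT(0) cube complexes) have bounded orbits. Restricting to median graphs of cubical dimension $\leq n$ defines the property \FWn{}. We have
$$\PT \Rightarrow \FW \Rightarrow \cdots \Rightarrow (\mathrm{FW}_2) \Rightarrow (\mathrm{FW}_1)=\FA.$$
In this article, we determine the exact complexity of all the properties to the right of \PT{}. Our main result is:

\begin{thm}\label{thm:Main}
Let $I \subset \N$ be a $\Pi^0_2$ set. There is an algorithm that associates to every $k \in \N$ a finite presentation of a torsion-free hyperbolic group $\Gamma_k$ with finite abelianisation such that:
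\begin{itemize}
	\item if $k \in I$, then $\Gamma_k$ satisfies \FW{};
	\item if $k \notin I$, then $\Gamma_k$ is a non-trivial amalgamated product.
\end{itemize}
Moreover, for each of the properties \FA{}, \FWn{}, and \FW{}, the finite presentations of the groups satisfying it form a $\Pi^0_2$-complete set.
\end{thm}

Informally, a problem is $\Pi^0_2$-complete if it is exactly as hard as deciding whether a program halts on infinitely many inputs. Such a problem is strictly harder than the halting problem. A classical example in group theory is torsion-freeness \cite{Lem97}. As far as we know, none of the properties in Theorem~\ref{thm:Main} was known not to be semi-decidable.

We deduce a negative solution to the problem of Bartholomew and Dunwoody. Below, a \emph{decomposition} of a group $G$ is an expression of $G$ as a possibly trivial amalgamated product $A \ast_C B$ or as an HNN extension $A \ast_C$, where the subgroups involved are specified by finite generating sets.

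\begin{cor}\label{cor:Main}
None of the following algorithms exists, even if the input is promised to be a finite presentation of a torsion-free hyperbolic group $G$:
\begin{itemize}
	\item an algorithm that halts if and only if $G$ satisfies \FA{} (resp.\ \FWn{}, \FW{});
	\item an algorithm that decides whether $G$ splits (resp.\ has a codimension-one subgroup), given an oracle for the membership problem of all finitely generated subgroups of all finitely presented groups;
	\item an algorithm that outputs a finite list of decompositions of $G$, at least one of which is non-trivial if $G$ splits.
\end{itemize}
\end{cor}

Theorem~\ref{thm:Main} relies on a construction that translates the rationality of a real number into the existence of a splitting. We say that a program \emph{approximates} $\alpha \in \R$ if, on every input $j \in \N$, it outputs a rational number at distance $\leq 2^{-j}$ from $\alpha$.

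\begin{thm}\label{thm:Real}
There is an algorithm that, given a program approximating a real number $\alpha>0$, outputs a finite presentation of a group $G$ with finite abelianisation for which the following assertions are equivalent:
\begin{itemize}
	\item $\alpha$ is rational;
	\item $G$ is a non-trivial amalgamated product;
	\item $G$ has a codimension-one subgroup;
	\item $G$ acts on a quasi-median graph with unbounded orbits.
\end{itemize}
\end{thm}

The groups $\Gamma_k$ are built from Kazhdan groups. For \FA{}, the difficulty persists among small cancellation groups, although these are cubulated \cite{Wis04} and virtually special~\cite{Ago13}:

\begin{cor}\label{cor:SmallCancellation}
The finite $C'(1/6)$ presentations of the groups satisfying \FA{} form a $\Pi^0_2$-complete set.
\end{cor}

Real trees behave differently, since the corresponding fixed-point property \FR{} is semi-decidable. We discuss this at the end of the article, where we also explain that Theorem~\ref{thm:Main} is incompatible with a statement from the preprint \cite{Dun12}.

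\paragraph{A few words on the proof of Theorem~\ref{thm:Real}.} The first step is to encode $\alpha$ in a finitely presented ring $R$ with two central elements $x,y$, which behave as if they had valuations $1$ and $\alpha$. Namely, $y^q$ divides $x^p$ when $p>q\alpha$, and $x^p$ divides $y^q$ when $p<q\alpha$. These infinitely many conditions are derived from finitely many relations thanks to Matiyasevich's theorem.

Next, we consider the Steinberg group $\St_4(R)$, which is finitely presented and satisfies \PT{}. We think of its elements as $2 \times 2$ block matrices, and we denote by $U^+$ and $U^-$ its upper and lower unipotent subgroups. The group $G$ is obtained by adding two commuting elements $a,b$, which act on $U^+$ as the multiplications by $x,y$ and which are inverted by the element exchanging the two blocks. Then the line $p+q\alpha=0$ cuts $\Z^2=\{a^pb^q\}$ into two half-planes, one contracting $U^+$ and the other contracting $U^-$.

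If $\alpha$ is rational, $G$ maps to an amalgam of two stabilisers of lattices, modelled on the Ihara--Serre decomposition of $\mathrm{SL}_2$ over a local field \cite[Chapter~II]{Ser80}. If $\alpha$ is irrational, we use the relative ends of $\Z^2$. Its codimension-one subgroups are infinite cyclic, so an action of $\Z^2$ on a median graph involves only finitely many directions, all of them rational. None of them is parallel to our line. This allows us to write one vertex both as a limit of linear combinations of vertices fixed by $U^+$ and as a limit of linear combinations of vertices fixed by $U^-$, in the spirit of the Mautner phenomenon. This vertex turns out to have a finite orbit.

\paragraph{Organisation of the article.} Section~\ref{section:Prel} collects what we need about median graphs, Steinberg groups, and computability. Our rings and groups are constructed in Sections~\ref{section:Rings} and~\ref{section:Groups}. The irrational and rational cases are treated in Sections~\ref{section:Irrational} and~\ref{section:Rational}. In Section~\ref{section:Upper}, we show that our fixed-point properties are $\Pi^0_2$. The statements above are proved in Section~\ref{section:Proof}, and Section~\ref{section:RealTrees} deals with real trees.

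\section{Preliminaries}\label{section:Prel}

Throughout the article, $\N$ contains $0$, rings are associative and unital, and $[g,h]:=ghg^{-1}h^{-1}$.

\subsection{Median graphs and relative ends}

Let a group $G$ act on a set $\Omega$. A subset $M \subset \Omega$ is \emph{commensurated} if $M \triangle gM$ is finite for every $g \in G$. It is \emph{transfixed} if $M \triangle M'$ is finite for some $G$-invariant subset $M'$. The main example of a commensurated subset is the set of the halfspaces containing a given vertex in a median graph on which $G$ acts.

\begin{prop}\label{prop:FW}
For a finitely generated group $G$, the following assertions are equivalent:
\begin{itemize}
	\item[(i)] $G$ satisfies \FW{};
	\item[(ii)] every commensurated subset of every $G$-set is transfixed;
	\item[(iii)] $G$ has no codimension-one subgroup;
	\item[(iv)] every action of $G$ on a quasi-median graph has bounded orbits.
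\end{itemize}
They hold if $G$ satisfies \PT{}.
\end{prop}

\begin{proof}
For the equivalence of (i), (ii), (iii) and for the last assertion, which go back to \cite{Sag95,Ger98,NR98}, see \cite[Section~1.1]{Cor13}. Median graphs are quasi-median, so (iv) implies (i). Conversely, by \cite[Section~3.2]{Gen26}, the graph of prisms of a quasi-median graph $X$ is median, and the vertex-set of $X$ embeds in it equivariantly with distances multiplied by two. So (i) implies (iv).
\end{proof}

We will need the standard fact that \FW{} is stable under extensions.

\begin{lemma}\label{lem:Extension}
Let $1 \to N \to G \to Q \to 1$ be a short exact sequence of finitely generated groups. If $N$ and $Q$ satisfy \FW{}, then so does $G$.
\end{lemma}

\begin{proof}
Let $M \subset \Omega$ be commensurated by $G$. After a finite modification, $M$ is $N$-invariant. Let $\Omega_0$ be the union of the finite $N$-orbits, which is $G$-invariant. Each $M \triangle gM$ is finite and $N$-invariant, hence contained in $\Omega_0$. So $M \setminus \Omega_0$ is $G$-invariant. The image of $M \cap \Omega_0$ in the set of the finite $N$-orbits is commensurated by $Q$, hence transfixed. Taking preimages, we find that $M \cap \Omega_0$ is transfixed too.
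\end{proof}

In order to keep track of dimensions, we use the following terminology. Given a finite generating set $S$ of $G$, the vertices of $\mathrm{Sch}(G,H)$ are the cosets $Hg$, and its edges join $Hg$ to $Hgs$ for $s \in S$.

\begin{definition}
A \emph{cut} of $G$ is a pair $(H,A)$, where $H \leq G$ is a subgroup and $A=HA$ is a subset of $G$, such that the image of $A$ in $\mathrm{Sch}(G,H)$ and its complement are both infinite and are joined by only finitely many edges. Two subsets $A_1,A_2 \subset G$ \emph{cross} if each of $A_1,A_1^c$ intersects each of $A_2,A_2^c$. The \emph{width} of $(H,A)$ is the supremum of the sizes of the families of pairwise crossing translates $gA$.
\end{definition}

\begin{thm}[\cite{Sag95,Ger98,NR98}]\label{thm:Sageev}
Let $n \in \N_{\geq 1} \cup \{\infty\}$. A finitely generated group acts with unbounded orbits on a median graph of cubical dimension $\leq n$ if and only if it has a cut of width $\leq n$.
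\end{thm}

\begin{proof}
We only explain why the usual correspondence respects the bound $n$. Given a cut $(H,A)$, the group $G$ acts with unbounded orbits on Sageev's cube complex dual to the translates of $\{A,A^c\}$. By construction, each $k$-cube of this complex yields $k$ pairwise crossing translates of $A$.

Conversely, let $G$ act with unbounded orbits on a median graph of cubical dimension $\leq n$. Fix a vertex $o$ and let $M$ be the set of the halfspaces containing it, so that $|M \triangle gM|=2d(o,go)$. As $G$ is finitely generated, the sets $M \triangle gM$ are all contained in a fixed finite union of orbits. Hence there is an orbit $G \cdot D$ in which $M$ is infinite and has infinite complement. Set $H:=\mathrm{stab}(D)$ and $A:=\{g \in G \mid go \in D\}$. The bijection $Hg \mapsto g^{-1}D$ shows that $(H,A)$ is a cut. Crossing translates of $A$ come from transverse hyperplanes, so the width is $\leq n$.
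\end{proof}

\subsection{Steinberg groups}

Given a ring $R$, the \emph{Steinberg group} $\St_4(R)$ is generated by symbols $E_{ij}(r)$, where $r \in R$ and $1 \leq i \neq j \leq 4$, subject to the relations
\begin{itemize}
	\item $E_{ij}(r)E_{ij}(r')=E_{ij}(r+r')$;
	\item $[E_{ij}(r),E_{jk}(r')]=E_{ik}(rr')$ if $i,j,k$ are pairwise distinct;
	\item $[E_{ij}(r),E_{kl}(r')]=1$ if $j \neq k$ and $i \neq l$.
\end{itemize}
It is a perfect group. Sending each $E_{ij}(r)$ to the corresponding elementary matrix defines a morphism $\St_4(R) \to \mathrm{GL}_4(R)$.

\begin{thm}\label{thm:Steinberg}
Let $R$ be a ring.
\begin{itemize}
	\item \emph{\cite{EJ10}} If $R$ is finitely generated, then $\St_4(R)$ satisfies \PT{}.
	\item \emph{\cite[Theorem~3]{KM99}} If $R$ is finitely presented, then so is $\St_4(R)$.
\end{itemize}
\end{thm}

We record two elementary lemmas, the first of which is classical.

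\begin{lemma}\label{lem:Weyl}
Set $w_{ij}:=E_{ij}(1)E_{ji}(-1)E_{ij}(1)$ and let $\sigma$ be the transposition $(i\,j)$. Then $w_{ij}E_{kl}(r)w_{ij}^{-1}=E_{\sigma(k)\sigma(l)}(\pm r)$, with a sign that does not depend on $r$.
\end{lemma}

\begin{proof}
This is clear if $k,l \notin \{i,j\}$. If $k \in \{i,j\}$ and $l \notin \{i,j\}$, the subgroup $\{E_{il}(r)E_{jl}(r') \mid r,r' \in R\}$ is normalised by $w_{ij}$ and embeds in $\mathrm{GL}_4(R)$, so the formula can be checked on matrices. The case where $l \in \{i,j\}$ and $k \notin \{i,j\}$ is symmetric. If $\{k,l\}=\{i,j\}$, write $E_{kl}(r)=[E_{kh}(r),E_{hl}(1)]$ with $h \notin \{i,j\}$ and apply the previous cases.
\end{proof}

\begin{lemma}\label{lem:Effective}
Fix a finite set $\Sigma$. There is an algorithm that, given elements $r_1,\ldots,r_h$ of the free ring $\Z\langle \Sigma \rangle$, outputs a finite presentation of $\St_4(\Z\langle \Sigma \rangle/(r_1,\ldots,r_h))$, in which a word representing any given $E_{ij}(r)$ can be computed.
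\end{lemma}

\begin{proof}
Fix once and for all a finite presentation of $\St_4(\Z\langle \Sigma \rangle)$ and words representing the $E_{ij}(c)$ for $c \in \Sigma \cup \{1\}$. The defining relations then provide a word for every $E_{ij}(r)$. Add the relators $E_{12}(r_1),\ldots,E_{12}(r_h)$. The elements $r$ such that all the $E_{ij}(r)$ vanish in the quotient form a two-sided ideal, which contains $r_1,\ldots,r_h$ by Lemma~\ref{lem:Weyl}. So this quotient is the desired Steinberg group.
\end{proof}

\subsection{The arithmetical hierarchy}

We refer to \cite{Soa87} for background. A set $I \subset \N$ is $\Pi^0_2$ if it can be written as $\{k \mid \forall m\, \exists l\ \theta(k,m,l)\}$ for some decidable relation $\theta$. It is \emph{$\Pi^0_2$-complete} if, in addition, every $\Pi^0_2$ set is the preimage of $I$ under some computable function. Such sets exist. They are not recursively enumerable, and they cannot be decided with an oracle for a recursively enumerable set. Finite presentations and programs are identified with integers in the usual way.

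The next lemma is folklore.

\begin{lemma}\label{lem:Irrationality}
Let $I \subset \N$ be a $\Pi^0_2$ set. From $k \in \N$, one can compute a program approximating a real number $\alpha_k>0$ which is irrational if and only if $k \in I$.
\end{lemma}

\begin{proof}
Let $\theta$ be as above. Consider the procedure that looks for an $l$ satisfying $\theta(k,0,l)$, then for an $l$ satisfying $\theta(k,1,l)$, and so on. Let $J_k \subset \N_{\geq 1}$ be the set of the times at which one of these searches succeeds. It is decidable uniformly in $k$, and it is infinite if and only if $k \in I$. Set
$$\alpha_k:=1+\sum_{j \in J_k} 2^{-j^2}.$$
The partial sums approximate $\alpha_k$ at the required speed. If $J_k$ is finite, $\alpha_k$ is rational. Otherwise, its binary expansion is not eventually periodic.
\end{proof}

Finally, we need the theorem of Davis, Putnam, Robinson, and Matiyasevich.

\begin{thm}[see \cite{Mat93}]\label{thm:MRDP}
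For every recursively enumerable set $P \subset \N^k$, there exist $l \in \N$ and a polynomial $\Phi$ in $k+l$ variables with integer coefficients such that $P=\{p \in \N^k \mid \exists z \in \N^l,\ \Phi(p,z)=0\}$.
\end{thm}

\section{From real numbers to rings}\label{section:Rings}

In this section, we encode a real number in the divisibility relation of a finitely presented ring. Using Diophantine equations to write finite presentations is an old device; see the survey \cite{KS95}. Here, we must also make sure that our two distinguished elements do not become more divisible than required. This is the purpose of the representations below.

\begin{definition}
A \emph{marked ring} $(R,x,y)$ is a finitely presented ring $R$ together with two central elements $x,y \in R$. It \emph{has slope} $\alpha>0$ if, for all $p,q \in \N$,
$$p>q\alpha \ \Rightarrow\ x^p \in y^qR \qquad \text{and} \qquad p<q\alpha \ \Rightarrow\ y^q \in x^pR.$$
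\end{definition}

\begin{definition}
Let $m,n \geq 1$ be integers and $\pi$ an indeterminate. An \emph{$(m,n)$-representation} of a marked ring $(R,x,y)$ is a ring morphism $R \to \mathrm{End}_{\Q[\pi]}(V)$, where $V$ is a non-zero free $\Q[\pi]$-module, sending $x$ to $\pi^m \mathrm{Id}$ and $y$ to $\pi^n \mathrm{Id}$.
\end{definition}

The module $V$ is allowed to have infinite rank. Our goal is to prove:

\begin{thm}\label{thm:Ring}
There exist a finite set $\Sigma \supset \{x,y\}$ and an algorithm that, given a program approximating $\alpha>0$, outputs a finite presentation over $\Sigma$ of a marked ring $(R,x,y)$ such that:
\begin{itemize}
	\item $(R,x,y)$ has slope $\alpha$;
	\item $(R,x,y)$ admits an $(m,n)$-representation for all $m,n \geq 1$ satisfying $\alpha=n/m$.
\end{itemize}
\end{thm}

\begin{proof}
Let $P_+$ (resp.\ $P_-$) be the set of the triples $(\kappa,p,q) \in \N^3$ such that, on some input $j$, the program $\kappa$ outputs a rational number $r$ with $p>q(r+2^{-j})$ (resp.\ $p<q(r-2^{-j})$). Both sets are recursively enumerable. By Theorem~\ref{thm:MRDP}, we can fix $d \geq 2$ and two integer polynomials $\Phi_+,\Phi_-$ in $1+d$ variables such that $(\kappa,p,q) \in P_\pm$ if and only if $\Phi_\pm(\kappa,z)=0$ for some $z \in \N^d$ with $(z_1,z_2)=(p,q)$.

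Now, let $\kappa$ be a program approximating $\alpha$, and set $\varphi_\pm:=\Phi_\pm(\kappa,\cdot)$. For all $p,q \in \N$,
\begin{equation}\label{eq:Dioph}
\begin{array}{lcl}
p>q\alpha & \Leftrightarrow & \varphi_+(z)=0 \text{ for some } z \in \N^d \text{ with } (z_1,z_2)=(p,q), \\
p<q\alpha & \Leftrightarrow & \varphi_-(z)=0 \text{ for some } z \in \N^d \text{ with } (z_1,z_2)=(p,q).
\end{array}
\end{equation}
Let $R$ be the ring generated by
$$\Sigma:=\{x,y,X,Y,C_+,C_-,D_+,D_-,u,\bar u\} \cup \{v_i,\bar v_i,Z_i \mid 1 \leq i \leq d\}$$
subject to the following relations, where $1 \leq i,j \leq d$ and $\delta_{ij}$ is the Kronecker symbol:
\begin{itemize}
	\item[(R1)] $x$ and $y$ commute with all the generators;
	\item[(R2)] $\bar uu=1$ and $\bar v_iv_i=1$;
	\item[(R3)] $Z_iu=0$ and $Xu=Yu=u$;
	\item[(R4)] $Z_iv_j=v_j(Z_i+\delta_{ij})$, \ $Xv_j=x^{\delta_{1j}}v_jX$, \ and $Yv_j=y^{\delta_{2j}}v_jY$;
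	\item[(R5)] $X=C_+Y+D_+\varphi_+(Z_1,\ldots,Z_d)$ and $Y=C_-X+D_-\varphi_-(Z_1,\ldots,Z_d)$.
\end{itemize}
In (R5), the variables of each monomial are written in increasing order. The set $\Sigma$ does not depend on $\kappa$, and the relations are computable from $\kappa$.

\begin{claim}\label{claim:Slope}
The marked ring $(R,x,y)$ has slope $\alpha$.
\end{claim}

For $z \in \N^d$, set $u_z:=v_1^{z_1} \cdots v_d^{z_d}u$. By (R2), $u_z$ has a left inverse $\bar u_z$. By (R1), (R3), and (R4),
$$Z_iu_z=z_iu_z, \qquad Xu_z=x^{z_1}u_z, \qquad Yu_z=y^{z_2}u_z.$$
In particular, $\varphi_\pm(Z_1,\ldots,Z_d)u_z=\varphi_\pm(z)u_z$. Assume that $p>q\alpha$, and let $z$ be a zero of $\varphi_+$ given by (\ref{eq:Dioph}). Multiplying the first relation of (R5) by $\bar u_z$ on the left and by $u_z$ on the right yields $x^p=y^q \, \bar u_zC_+u_z$. If $p<q\alpha$, the second relation similarly yields $y^q=x^p \, \bar u_zC_-u_z$ for a suitable $z$. This proves Claim~\ref{claim:Slope}.

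\begin{claim}\label{claim:Rep}
If $\alpha=n/m$, then $(R,x,y)$ admits an $(m,n)$-representation.
\end{claim}

Let $V$ be the free $\Q[\pi]$-module with basis the set of all infinite sequences of elements of $\N^d$. We write $(z,w)$ for the sequence with first term $z$ and tail $w$, and $\epsilon_1,\ldots,\epsilon_d$ for the standard basis of $\Z^d$. Let $x,y$ act as $\pi^m,\pi^n$, and set
$$u \cdot w:=(0,w), \qquad \bar u \cdot (z,w):=w, \qquad v_i \cdot (z,w):=(z+\epsilon_i,w).$$
Let $\bar v_i$ send $(z,w)$ to $(z-\epsilon_i,w)$ if $z_i>0$, and to the zero vector otherwise. The remaining generators act diagonally. The vector $(z,w)$ is multiplied by $z_i$, $\pi^{mz_1}$, $\pi^{nz_2}$ under $Z_i$, $X$, $Y$ respectively, and by the following scalars under $C_\pm$ and $D_\pm$:
$$(C_+,D_+) : \left\{ \begin{array}{ll} (\pi^{mz_1-nz_2},\,0) & \text{if } \varphi_+(z)=0 \\ (0,\,\pi^{mz_1}/\varphi_+(z)) & \text{otherwise,} \end{array} \right.$$
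$$(C_-,D_-) : \left\{ \begin{array}{ll} (\pi^{nz_2-mz_1},\,0) & \text{if } \varphi_-(z)=0 \\ (0,\,\pi^{nz_2}/\varphi_-(z)) & \text{otherwise.} \end{array} \right.$$
These scalars do belong to $\Q[\pi]$. Indeed, by (\ref{eq:Dioph}), $\varphi_+(z)=0$ implies $mz_1>nz_2$, and $\varphi_-(z)=0$ implies $nz_2>mz_1$. The relations (R1)--(R5) hold on each basis vector by construction. This proves Claim~\ref{claim:Rep}, and the theorem.
\end{proof}

\section{From rings to groups}\label{section:Groups}

Let $(R,x,y)$ be a marked ring, with a finite generating set $\Sigma$. Let $T$ be the free abelian group with basis $\{a,b\}$, written multiplicatively. Set $s:=w_{13}w_{24} \in \St_4(R)$.

\begin{definition}
The group $G(R,x,y)$ is the quotient of the free product $\St_4(R) \ast T$ by the relations
\begin{itemize}
	\item[(G1)] $sas^{-1}=a^{-1}$ and $sbs^{-1}=b^{-1}$;
	\item[(G2)] $a$ and $b$ commute with $E_{12}(c)$, $E_{21}(c)$, $E_{34}(c)$, $E_{43}(c)$ for every $c \in \Sigma \cup \{1\}$;
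	\item[(G3)] $aE_{13}(1)a^{-1}=E_{13}(x)$ and $bE_{13}(1)b^{-1}=E_{13}(y)$.
\end{itemize}
\end{definition}

By Theorem~\ref{thm:Steinberg}, $G:=G(R,x,y)$ is finitely presented. We use the same notation for the elements of $\St_4(R)$ and $T$ and for their images in $G$, although we do not claim that these two groups embed. Let $K$ denote the image of $\St_4(R)$, and consider its subgroups
$$U^+:=\langle E_{ij}(r) \mid i \leq 2<j,\ r \in R \rangle \quad \text{and} \quad U^-:=\langle E_{ji}(r) \mid i \leq 2<j,\ r \in R \rangle.$$

\begin{lemma}\label{lem:Basic}
The following assertions hold:
\begin{itemize}
	\item $K=\langle U^+,U^- \rangle$ and $sU^+s^{-1}=U^-$;
	\item the subgroup $N:=\langle t^{-1}Kt \mid t \in T \rangle$ is normal of index $\leq 4$ in $G$;
	\item $G$ has finite abelianisation.
\end{itemize}
\end{lemma}

\begin{proof}
We have $E_{12}(r)=[E_{13}(r),E_{32}(1)] \in \langle U^+,U^- \rangle$, and similarly for $E_{21}(r)$, $E_{34}(r)$, and $E_{43}(r)$. The equality $sU^+s^{-1}=U^-$ follows from Lemma~\ref{lem:Weyl}. The subgroup $N$ contains $K$ and is normalised by $T$, so it is normal. By (G1), the quotient $G/N$ is generated by two commuting elements of order $\leq 2$. Finally, $K$ is perfect, so $N$ is contained in the commutator subgroup of $G$.
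\end{proof}

Next, we show that (G3) propagates to the whole of $U^+$.

\begin{lemma}\label{lem:Multiplication}
For all $i \leq 2<j$ and $r \in R$, we have $aE_{ij}(r)a^{-1}=E_{ij}(xr)$ and $bE_{ij}(r)b^{-1}=E_{ij}(yr)$.
\end{lemma}

\begin{proof}
By symmetry, it suffices to deal with $a$. Let $R_{ij}$ be the additive group of the elements $r \in R$ satisfying the first formula. Set $i':=3-i$ and $j':=7-j$. Given $r \in R_{ij}$ and $c \in \Sigma \cup \{1\}$, conjugate by $a$ the identities
$$E_{i'j}(cr)=[E_{i'i}(c),E_{ij}(r)] \quad \text{and} \quad E_{ij'}(r)=[E_{ij}(r),E_{jj'}(1)].$$
Using (G2) and the fact that $x$ is central, we find that $cr \in R_{i'j}$ and $r \in R_{ij'}$. Taking $c=1$ shows that the four groups $R_{ij}$ coincide. This common additive group is stable under left multiplication by $\Sigma$, and it contains $1$ by (G3). So it is equal to $R$.
\end{proof}

\begin{prop}\label{prop:Contraction}
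Assume that $(R,x,y)$ has slope $\alpha$, and define $\chi : T \to \R$ by $\chi(a^pb^q):=p+q\alpha$. If $t \in T$ satisfies $\chi(t)>0$, then
$$tU^+t^{-1} \leq U^+ \quad \text{and} \quad t^{-1}U^-t \leq U^-.$$
\end{prop}

\begin{proof}
There exist $p,q \in \N$ such that $t=a^pb^q$, or $t=a^pb^{-q}$ with $p>q\alpha$, or $t=a^{-p}b^q$ with $p<q\alpha$. In the first case, $tU^+t^{-1} \leq U^+$ by Lemma~\ref{lem:Multiplication}. In the second case, write $x^p=y^qc$ with $c \in R$. For all $i \leq 2<j$ and $r \in R$,
$$a^pE_{ij}(r)a^{-p}=E_{ij}(x^pr)=E_{ij}(y^qcr)=b^qE_{ij}(cr)b^{-q},$$
hence $tE_{ij}(r)t^{-1}=E_{ij}(cr) \in U^+$. The third case is symmetric. This proves the first inclusion. Conjugating it by $s$ gives the second one.
\end{proof}

\section{Irrational slopes}\label{section:Irrational}

In this section, we prove the first half of Theorem~\ref{thm:Real}.

\begin{thm}\label{thm:Irrational}
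If a marked ring $(R,x,y)$ has an irrational slope, then $G(R,x,y)$ satisfies \FW{}.
\end{thm}

We start with a description of the subsets commensurated by $T \simeq \Z^2$. It is a simple case of the analysis of abelian groups made in \cite{Cor13}. An orbit is \emph{free} if its points have trivial stabilisers in $T$.

\begin{lemma}\label{lem:Abelian}
Let $T$ act on a set $\Omega$ and commensurate a subset $M$. There exist a subset $M' \subset \Omega$ and non-trivial elements $t_1,\ldots,t_k \in T$, with $k \geq 1$, such that:
\begin{itemize}
	\item $M \triangle M'$ is finite and contained in the union of the free orbits;
	\item for every orbit $O$, the set $M' \cap O$ is invariant under some $t_i$.
\end{itemize}
\end{lemma}

\begin{proof}
Call \emph{exceptional} the finitely many orbits that meet $(M \triangle aM) \cup (M \triangle bM)$. If $O$ is not exceptional, then $M \cap O$ is $T$-invariant. If $O$ is exceptional and free, then $M \cap O$ can be identified with a subset of the Cayley graph of $\Z^2$ with finite boundary. As $\Z^2$ is one-ended, $M \cap O$ is finite or cofinite in $O$, and we replace it with $\emptyset$ or $O$ accordingly. This defines $M'$. Finally, each exceptional orbit that is not free is fixed pointwise by some non-trivial element, because $T$ is abelian. We take for the $t_i$ these finitely many elements together with~$a$.
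\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Irrational}.]
Let $G:=G(R,x,y)$ act on a set $\Omega$ and commensurate a subset $M$. According to Proposition~\ref{prop:FW}, we have to show that $M$ is transfixed. The subgroup $K$ satisfies \PT{} by Theorem~\ref{thm:Steinberg}. So, after a finite modification, we may assume that $M$ is $K$-invariant.

Let $G$ act linearly on the group $\Z^\Omega$ of all the functions $\Omega \to \Z$, by $(gf)(\omega):=f(g^{-1}\omega)$. The functions fixed by a given subgroup of $G$ form a subgroup of $\Z^\Omega$ that is closed under pointwise convergence. Let $M'$ and $t_1,\ldots,t_k$ be given by Lemma~\ref{lem:Abelian}, applied to the induced action of $T$. Let $f$ and $f'$ be the indicator functions of $M$ and $M'$. Finally, let $\chi$ be as in Proposition~\ref{prop:Contraction}. Since the slope is irrational, $\chi$ is injective.

\begin{claim}\label{claim:HalfPlanes}
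Let $t \in T$. The function $tf$ is fixed by $U^+$ if $\chi(t)<0$, and by $U^-$ if $\chi(t)>0$.
\end{claim}

By Proposition~\ref{prop:Contraction}, we have $t^{-1}U^+t \leq K$ in the first case and $t^{-1}U^-t \leq K$ in the second case. As $K$ fixes $f$, this proves Claim~\ref{claim:HalfPlanes}.

\begin{claim}\label{claim:Fixed}
For every $t \in T$, the function $tf'$ is fixed by $K$.
\end{claim}

We first show that it is fixed by $U^+$. The conclusion of Lemma~\ref{lem:Abelian} still holds if some of the $t_i$ are replaced with their inverses. Since $\chi$ is injective, we can therefore assume that $\chi(t_i)<0$ for every $i$. For every $n \geq 1$, we have
$$(1-t_1^n) \cdots (1-t_k^n)f'=0.$$
Indeed, these operators commute, they act on each $T$-orbit separately, and the restriction of $f'$ to each orbit is killed by one of them. Set $t_J:=\prod_{i \in J} t_i$ for every non-empty $J \subset \{1,\ldots,k\}$. Expanding the product and applying $t$, we get
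\begin{equation}\label{eq:Expand}
tf'=\sum_{J \neq \emptyset} (-1)^{|J|+1} \, tt_J^nf+\sum_{J \neq \emptyset} (-1)^{|J|+1} \, tt_J^n(f'-f).
\end{equation}
Each $t_J$ satisfies $\chi(t_J)<0$. This has two consequences. First, $\chi(tt_J^n)<0$ for $n$ large enough, and then the first sum in (\ref{eq:Expand}) is fixed by $U^+$ according to Claim~\ref{claim:HalfPlanes}. Second, the elements $tt_J^n$, $n \geq 1$, are pairwise distinct. Since the support of $f'-f$ is finite and contained in free orbits, the second sum converges pointwise to zero as $n \to \infty$. Thus, $tf'$ is a pointwise limit of functions fixed by $U^+$, so it is fixed by $U^+$.

Replacing all the $t_i$ with their inverses, the same argument shows that $tf'$ is fixed by $U^-$. As $K=\langle U^+,U^- \rangle$, this proves Claim~\ref{claim:Fixed}.

It follows that $M'$ is invariant under the subgroup $N$ from Lemma~\ref{lem:Basic}, which has finite index. So $M'$ has only finitely many $G$-translates, and each of them has finite symmetric difference with $M$. Their intersection is a $G$-invariant subset having finite symmetric difference with $M$.
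\end{proof}

\section{Rational slopes}\label{section:Rational}

We turn to the second half of Theorem~\ref{thm:Real}.

\begin{thm}\label{thm:Rational}
If a marked ring $(R,x,y)$ admits a $(2m,2n)$-representation for some $m,n \geq 1$, then $G(R,x,y)$ is a non-trivial amalgamated product.
\end{thm}

\begin{proof}
Let $V$ be the module underlying the representation. Set $L:=V \oplus V$ and $\hat L:=L \otimes_{\Q[\pi]} \Q[\pi,\pi^{-1}]$. As $V$ is free and non-zero, $\pi L \subsetneq L \subset \hat L$. We write the automorphisms of the $\Q[\pi,\pi^{-1}]$-module $\hat L \oplus \hat L$ as $2 \times 2$ matrices with entries in $\mathrm{End}(\hat L)$. In this automorphism group, consider the setwise stabilisers
$$P_0:=\mathrm{stab}(L \oplus L), \qquad P_1:=\mathrm{stab}(\pi L \oplus L), \qquad C:=P_0 \cap P_1.$$
Let $\Pi:=P_0 \ast_C P_1$ be their abstract amalgamated product. We denote by $[g]_i$ the image in $\Pi$ of an element $g \in P_i$, so that $[g]_0=[g]_1$ when $g \in C$. Our goal is to construct a morphism $G(R,x,y) \to \Pi$. Set
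$$\sigma_0:=\begin{pmatrix} 0 & 1 \\ -1 & 0 \end{pmatrix}, \qquad \sigma_1:=\begin{pmatrix} 0 & \pi \\ -\pi^{-1} & 0 \end{pmatrix}, \qquad \delta:=\sigma_1\sigma_0^{-1}=\begin{pmatrix} \pi & 0 \\ 0 & \pi^{-1} \end{pmatrix}.$$
Then $\sigma_0 \in P_0 \setminus C$ and $\sigma_1 \in P_1 \setminus C$. Consequently,
$$\tau:=[\sigma_1]_1[\sigma_0]_0^{-1}$$
is cyclically reduced of length two, so it acts hyperbolically on the Bass--Serre tree of $\Pi$. Since $\sigma_0^2=\sigma_1^2=-1 \in C$, we have $[\sigma_0]_0^2=[\sigma_1]_1^2$, hence
\begin{equation}\label{eq:Flip}
[\sigma_0]_0 \, \tau \, [\sigma_0]_0^{-1}=[\sigma_0]_0[\sigma_1]_1[\sigma_0]_0^{-2}=[\sigma_0]_0[\sigma_1]_1^{-1}=\tau^{-1}.
\end{equation}

\begin{claim}\label{claim:Tau}
Let $g$ be one of the matrices
$$\begin{pmatrix} g_1 & 0 \\ 0 & g_2 \end{pmatrix} \text{ with } g_1,g_2 \in \mathrm{Aut}(L), \qquad \begin{pmatrix} 1 & h \\ 0 & 1 \end{pmatrix} \text{ with } h \in \mathrm{End}(L).$$
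Then $g$ and $\delta g \delta^{-1}$ belong to $P_0$, and $\tau[g]_0\tau^{-1}=[\delta g\delta^{-1}]_0$.
\end{claim}

Conjugation by $\delta$ fixes the first matrix and replaces $h$ with $\pi^2h$ in the second one. So $g,\delta g\delta^{-1} \in P_0$. The element $g':=\sigma_0^{-1}g\sigma_0$ is respectively equal to
$$\begin{pmatrix} g_2 & 0 \\ 0 & g_1 \end{pmatrix} \qquad \text{or} \qquad \begin{pmatrix} 1 & 0 \\ -h & 1 \end{pmatrix}.$$
In both cases, $g' \in C$. Therefore, $\delta g\delta^{-1}=\sigma_1g'\sigma_1^{-1}$ also belongs to $P_1$, hence to $C$, and
$$\tau[g]_0\tau^{-1}=[\sigma_1]_1[g']_0[\sigma_1]_1^{-1}=[\sigma_1]_1[g']_1[\sigma_1]_1^{-1}=[\delta g\delta^{-1}]_1=[\delta g\delta^{-1}]_0.$$
This proves Claim~\ref{claim:Tau}.

Our representation induces a morphism $\rho : \St_4(R) \to \mathrm{GL}_4(R) \to \mathrm{Aut}(V^4)=P_0$, which sends $s$ to $\sigma_0$. Define $\St_4(R) \ast T \to \Pi$ by
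$$g \mapsto [\rho(g)]_0 \ \text{ for } g \in \St_4(R), \qquad a \mapsto \tau^m, \qquad b \mapsto \tau^n.$$
The relations (G1) hold in $\Pi$ by (\ref{eq:Flip}). The elementary matrices appearing in (G2) are block-diagonal, so they commute with $\tau$ by Claim~\ref{claim:Tau}. By the same claim, conjugating $[\rho(E_{13}(1))]_0$ by $\tau^m$ multiplies its upper right block by $\pi^{2m}$, which yields $[\rho(E_{13}(x))]_0$. Likewise, conjugating it by $\tau^n$ yields $[\rho(E_{13}(y))]_0$. So (G3) holds too.

We have obtained an action of $G(R,x,y)$ on a tree in which $a$ is hyperbolic. This group is finitely generated, and it has finite abelianisation by Lemma~\ref{lem:Basic}. By \cite[Theorem~I.15]{Ser80}, it must be a non-trivial amalgamated product.
\end{proof}

\section{The complexity of cuts}\label{section:Upper}

Our fixed-point properties quantify over all actions, so it is not obvious that they belong to the arithmetical hierarchy. We deduce that they do from Theorem~\ref{thm:Sageev} and a compactness argument.

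\begin{prop}\label{prop:Upper}
For each of the properties \FA{}, \FWn{}, and \FW{}, the finite presentations of the groups satisfying it form a $\Pi^0_2$ set.
\end{prop}

\begin{proof}
Fix $n \in \N_{\geq 1} \cup \{\infty\}$, where $n=1$ corresponds to \FA{} and $n=\infty$ to \FW{}. Let $\langle S \mid \mathcal{R} \rangle$ be a finite presentation of a group $G$. Let $F$ be the free group over $S$, and $B_k \subset F$ its ball of radius $k$. Given $m \geq 1$, consider the following conditions on two subsets $H,A \subset F$:
\begin{itemize}
	\item[(a)] $H$ is a subgroup containing all the conjugates of the relators, and $HA \subset A$;
	\item[(b)] for all $g \in F$ and $s \in S^{\pm 1}$, if exactly one of $g,gs$ belongs to $A$, then $g \in HB_m$;
	\item[(c)] for every $k \geq m$, both $A$ and $F \setminus A$ intersect $B_{k+1} \setminus HB_k$;
	\item[(d)] if $n$ is finite, there do not exist $n+1$ pairwise crossing translates of $A$.
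\end{itemize}

\begin{claim}\label{claim:Certificate}
The group $G$ has a cut of width $\leq n$ if and only if these conditions can be satisfied for some $m$.
\end{claim}

By (a), a solution is the preimage of a pair consisting of a subgroup of $G$ and a union of its right cosets. By (b), (c), and (d), this pair is a cut of width $\leq n$.

Conversely, the preimage of such a cut satisfies (a) and (d). Choose $m$ such that the ball of radius $m$ around the trivial coset in the Schreier graph contains all the edges joining the two sides of the cut. Then (b) holds. Let $k \geq m$. Each side is infinite, so it contains a vertex at distance $>k$ from the trivial coset. A geodesic from this vertex to the trivial coset cannot change sides before reaching the ball of radius $m$. So each side contains a vertex at distance exactly $k+1$, which is (c). This proves Claim~\ref{claim:Certificate}.

Regard the statements ``$g \in H$'' and ``$g \in A$'', for $g \in F$, as propositional variables. Our four conditions are equivalent to a list $\mathcal{L}_m$ of propositional formulas, which can be enumerated from $m$ and from the presentation. Indeed, ``$g \in HB_k$'' is a finite disjunction of variables; and a failure of (d) is witnessed by finitely many elements of $F$, so it suffices to write one formula excluding each potential witness. By compactness, $\mathcal{L}_m$ has no solution if and only if some finite part of it has no solution.

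We conclude from Theorem~\ref{thm:Sageev} that $G$ satisfies our property if and only if, for every $m$, there exists $l$ such that the first $l$ formulas of $\mathcal{L}_m$ are contradictory. This is a $\Pi^0_2$ condition.
\end{proof}

\section{Proof of Theorem~\ref{thm:Main} and its consequences}\label{section:Proof}

\begin{proof}[Proof of Theorem~\ref{thm:Real}.]
Let $(R,x,y)$ be given by Theorem~\ref{thm:Ring}, and set $G:=G(R,x,y)$. A finite presentation of $G$ can be computed by Lemma~\ref{lem:Effective}, and $G$ has finite abelianisation by Lemma~\ref{lem:Basic}. If $\alpha=n/m$ is rational, then $(R,x,y)$ admits a $(2m,2n)$-representation, so $G$ is a non-trivial amalgamated product by Theorem~\ref{thm:Rational}. If $\alpha$ is irrational, then $G$ satisfies \FW{} by Theorem~\ref{thm:Irrational}. Since \FW{} implies \FA{}, Proposition~\ref{prop:FW} shows that the four assertions all hold in the former case and all fail in the latter.
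\end{proof}

In order to get hyperbolic groups, we use the Rips construction with Kazhdan kernel of Ollivier and Wise \cite{OW07}, in the form given by Belegradek and Osin. We include an argument showing that it is effective.

\begin{lemma}\label{lem:Rips}
There is an algorithm that, given a finite presentation of a group $Q$, outputs a finite presentation of a torsion-free hyperbolic group $\Gamma$ that surjects onto $Q$ with a kernel satisfying \PT{}.
\end{lemma}

\begin{proof}
Fix a finite presentation, with $l$ generators, of a non-elementary torsion-free hyperbolic group $\Lambda$ satisfying \PT{}, such as a torsion-free uniform lattice in $\mathrm{Sp}(2,1)$. By \cite[Corollary~1.2]{BO08}, there exists a torsion-free hyperbolic group surjecting onto $Q$ with kernel a quotient of $\Lambda$. We find one by running through all the finite presentations of groups $\Gamma$, endowed with $l$ words $h_1,\ldots,h_l$, and by testing in parallel whether:
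\begin{itemize}
	\item the $h_i$ satisfy the relations of $\Lambda$, they generate a normal subgroup of $\Gamma$, and the quotient by this subgroup is isomorphic to $Q$;
	\item $\Gamma$ is hyperbolic and torsion-free.
\end{itemize}
It suffices to check that both conditions are semi-decidable. For the first one, enumerate consequences of the relators and Tietze transformations. For the second one, Papasoglu's algorithm \cite{Pap96} halts exactly when $\Gamma$ is hyperbolic, and then provides a hyperbolicity constant, hence a solution to the word problem. Every finite subgroup is then conjugate into a ball $B$ of computable radius \cite[proof of Theorem~III.$\Gamma$.3.2]{BH99}. So it remains to verify that no non-trivial element of $B$ has order $\leq |B|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}.]
Given $k \in \N$, apply Theorem~\ref{thm:Real} to the program given by Lemma~\ref{lem:Irrationality}. We get a finite presentation of a group $G_k$ with finite abelianisation, which satisfies \FW{} if $k \in I$ and is a non-trivial amalgamated product otherwise. Let $\Gamma_k \twoheadrightarrow G_k$ be given by Lemma~\ref{lem:Rips}. As the kernel satisfies \PT{}, $\Gamma_k$ has finite abelianisation. If $k \in I$, then $\Gamma_k$ satisfies \FW{} by Lemma~\ref{lem:Extension}. If $k \notin I$, the splitting of $G_k$ lifts to $\Gamma_k$.

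Thus, every $\Pi^0_2$ set reduces to every property that follows from \FW{} and implies \FA{}. Together with Proposition~\ref{prop:Upper}, this proves the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Main}.]
Apply Theorem~\ref{thm:Main} to a $\Pi^0_2$-complete set $I$. An algorithm of the first kind would show that $I$ is recursively enumerable. The positive instances of the membership problem form a recursively enumerable set, so an algorithm of the second kind would decide $I$ with an oracle for such a set. Both conclusions are impossible.

Assume that an algorithm of the third kind exists, and apply it to $\Gamma_k$. Because $\Gamma_k$ has finite abelianisation, the output consists of amalgamated products $\Gamma_k=A_i \ast_{C_i} B_i$, $1 \leq i \leq l$. We have $k \in I$ if and only if all of them are trivial, i.e.\ if and only if $A_i=\Gamma_k$ or $B_i=\Gamma_k$ for every $i$. Whether a given finite set of words generates a finitely presented group is semi-decidable. So $I$ is recursively enumerable, a contradiction.
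\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:SmallCancellation}.]
The condition $C'(1/6)$ is decidable, so our set is $\Pi^0_2$ by Proposition~\ref{prop:Upper}. By Theorem~\ref{thm:Main}, it suffices to compute, from a finite presentation $\langle S \mid \mathcal{R} \rangle$ of a group $Q$, a finite $C'(1/6)$ presentation of a group $\Gamma$ that satisfies \FA{} if and only if $Q$ does. For this, we add three relators to Rips' construction \cite{Rip82}.

We may assume that the words in $\mathcal{R}$ are reduced and non-empty. Let $c,d$ be two new letters. Let $r_1,\ldots,r_h$ list the words of $\mathcal{R}$ together with the words $scs^{-1}$ and $sds^{-1}$ for $s \in S^{\pm 1}$. Choose an integer $\lambda \geq 100(h+1)$ larger than the lengths of the $r_i$, and set
$$W_i:=\prod_{j=1}^{100} cd^{\lambda+100i+j}, \qquad \Gamma:=\left\langle S,c,d \mid r_1W_1,\ldots,r_hW_h,\ c^{100\lambda},\ d^{100\lambda},\ (cd)^{100\lambda} \right\rangle.$$
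All these relators are cyclically reduced of length $\geq 100\lambda$. The exponents of $d$ in the $W_i$ are pairwise distinct and belong to $(\lambda,2\lambda]$. So a word $(cd^lc)^{\pm 1}$ with $l>\lambda$ occurs at most once in the cyclic relators and their inverses, and cannot be contained in a piece. Consequently, a piece of $r_iW_i$ meets at most three of the maximal powers of $d$ in $W_i$, and has length $\leq 8\lambda$. A piece common to two of the last three relators has length $\leq 1$. So the presentation is $C'(1/6)$.

The subgroup $\langle c,d \rangle$ is normal, with quotient $Q$. It satisfies \FA{} because $c$, $d$, and $cd$ have finite order \cite[I.6.5]{Ser80}. Since \FA{} is stable under quotients and extensions \cite[I.6.3]{Ser80}, $\Gamma$ satisfies \FA{} if and only if $Q$ does.
\end{proof}

\section{Simplicial trees versus real trees}\label{section:RealTrees}

A group satisfies \FR{} if each of its isometric actions on a real tree has a global fixed point. This property is open in the space of marked groups \cite{CM87,Sta09}, whereas \FA{} is not \cite{DM12,Min16}. The compactness argument behind the former assertion is effective. We spell it out, because it shows where the difficulty measured by Theorem~\ref{thm:Main} comes from. We refer to \cite{CM87,Chi01} for the basic facts about real trees used below.

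\begin{prop}\label{prop:FR}
The property \FR{} is semi-decidable for finite presentations.
\end{prop}

\begin{proof}
Let $G=\langle S \mid \mathcal{R} \rangle$ and let $F$ be the free group over $S$. We claim that $G$ fails \FR{} if and only if there is a function $\ell \in \prod_{g \in F} [0,2|g|]$ such that:
\begin{itemize}
	\item $\ell$ vanishes on all the conjugates of the relators;
	\item $(g,h) \mapsto \ell(g^{-1}h)$ is a $0$-hyperbolic pseudo-metric;
	\item $\ell(g^2)-\ell(g) \geq 1$ for some $g$ of length $\leq 2$.
\end{itemize}
Given such a function, $G$ acts on the associated $0$-hyperbolic metric space, hence on the real tree spanned by it. The last condition says that $g$ has translation length $\|g\| \geq 1$.

Conversely, let $G$ act on a real tree without a global fixed point. By Serre's lemma, some element of length $\leq 2$ is hyperbolic. Rescale the metric so that the largest translation length of such an element is $1$. If the characteristic subtrees of $s,s' \in S$ are at distance $D>0$, then $\|ss'\|=\|s\|+\|s'\|+2D$, so $D \leq 1/2$. By the Helly property, some point $o$ is at distance $\leq 1/4$ from the characteristic subtrees of all the generators. Each generator moves $o$ by at most $3/2$, so $\ell(g):=d(o,go)$ is a solution. This proves our claim.

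The conditions above form a computable list of closed conditions, each of which is a finite Boolean combination of linear inequalities with integer coefficients. By compactness, $G$ satisfies \FR{} if and only if finitely many of them have no common solution in $\prod_{g \in F} [0,2|g|]$. For a given finite sublist, this is decidable by linear programming.
\end{proof}

Apply Theorem~\ref{thm:Main} to a $\Pi^0_2$ set $I$ that is not recursively enumerable. By Proposition~\ref{prop:FR}, the integers $k$ such that $\Gamma_k$ satisfies \FR{} form a recursively enumerable subset of $I$, hence a proper subset. So some $\Gamma_k$ satisfies \FW{} but acts on a real tree without a global fixed point. Finitely generated groups satisfying \FA{} but not \FR{} were constructed in \cite{DM12,Min16}. The preprint \cite{Dun12} asserts that no such group is finitely presented. Theorem~\ref{thm:Main} shows that this assertion cannot hold as stated.

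\addcontentsline{toc}{section}{References}

{\footnotesize
\begin{thebibliography}{Mat93}

\bibitem[Ago13]{Ago13}
I.~Agol.
\newblock The virtual Haken conjecture (with an appendix by I.~Agol, D.~Groves, and J.~Manning).
\newblock {\em Doc. Math.}, 18:1045--1087, 2013.

\bibitem[BD12]{BD12}
A.~Bartholomew and M.~Dunwoody.
\newblock Proper decompositions of finitely presented groups.
\newblock {\em arxiv:1208.2127}, 2012.

\bibitem[BH99]{BH99}
M.~Bridson and A.~Haefliger.
\newblock {\em Metric spaces of non-positive curvature}.
\newblock Springer, Berlin, 1999.

\bibitem[BO08]{BO08}
I.~Belegradek and D.~Osin.
\newblock Rips construction and Kazhdan property (T).
\newblock {\em Groups Geom. Dyn.}, 2(1):1--12, 2008.

\bibitem[Chi01]{Chi01}
I.~Chiswell.
\newblock {\em Introduction to $\Lambda$-trees}.
\newblock World Scientific, 2001.

\bibitem[CM87]{CM87}
M.~Culler and J.~Morgan.
\newblock Group actions on $\mathbb{R}$-trees.
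\newblock {\em Proc. London Math. Soc. (3)}, 55(3):571--604, 1987.

\bibitem[Cor13]{Cor13}
Y.~Cornulier.
\newblock Group actions with commensurated subsets, wallings and cubings.
\newblock {\em arxiv:1302.5982}, 2013.

\bibitem[DM12]{DM12}
M.~Dunwoody and A.~Minasyan.
\newblock An (FA)-group that is not (F$\mathbb{R}$).
\newblock {\em arxiv:1203.3317}, 2012.

\bibitem[Dun12]{Dun12}
M.~Dunwoody.
\newblock Finitely presented groups acting on trees.
\newblock {\em arxiv:1203.6019}, 2012.

\bibitem[EJ10]{EJ10}
M.~Ershov and A.~Jaikin-Zapirain.
\newblock Property (T) for noncommutative universal lattices.
\newblock {\em Invent. Math.}, 179(2):303--347, 2010.

\bibitem[Gen26]{Gen26}
A.~Genevois.
\newblock Relative numbers of ends and quasi-median graphs.
\newblock {\em arxiv:2604.06686}, 2026.

\bibitem[Ger98]{Ger98}
V.~Gerasimov.
\newblock Fixed-point-free actions on cubings.
\newblock {\em Siberian Adv. Math.}, 8(3):36--58, 1998.

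\bibitem[JO84]{JO84}
W.~Jaco and U.~Oertel.
\newblock An algorithm to decide if a $3$-manifold is a Haken manifold.
\newblock {\em Topology}, 23(2):195--209, 1984.

\bibitem[KM99]{KM99}
S.~Krsti\'c and J.~McCool.
\newblock Presenting $\mathrm{GL}_n(k\langle T\rangle)$.
\newblock {\em J. Pure Appl. Algebra}, 141(2):175--183, 1999.

\bibitem[KS95]{KS95}
O.~Kharlampovich and M.~Sapir.
\newblock Algorithmic problems in varieties.
\newblock {\em Internat. J. Algebra Comput.}, 5(4-5):379--602, 1995.

\bibitem[Lem97]{Lem97}
S.~Lempp.
\newblock The computational complexity of torsion-freeness of finitely presented groups.
\newblock {\em Bull. Austral. Math. Soc.}, 56(2):273--277, 1997.

\bibitem[Mat93]{Mat93}
Y.~Matiyasevich.
\newblock {\em Hilbert's tenth problem}.
\newblock MIT Press, Cambridge, MA, 1993.

\bibitem[Min16]{Min16}
A.~Minasyan.
\newblock New examples of groups acting on real trees.
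\newblock {\em J. Topol.}, 9(1):192--214, 2016.

\bibitem[NR98]{NR98}
G.~Niblo and M.~Roller.
\newblock Groups acting on cubes and Kazhdan's property (T).
\newblock {\em Proc. Amer. Math. Soc.}, 126(3):693--699, 1998.

\bibitem[OW07]{OW07}
Y.~Ollivier and D.~Wise.
\newblock Kazhdan groups with infinite outer automorphism group.
\newblock {\em Trans. Amer. Math. Soc.}, 359(5):1959--1976, 2007.

\bibitem[Oza16]{Oza16}
N.~Ozawa.
\newblock Noncommutative real algebraic geometry of Kazhdan's property (T).
\newblock {\em J. Inst. Math. Jussieu}, 15(1):85--90, 2016.

\bibitem[Pap96]{Pap96}
P.~Papasoglu.
\newblock An algorithm detecting hyperbolic groups.
\newblock In {\em Geometric and computational perspectives on infinite groups}, pages 193--200. Amer. Math. Soc., 1996.

\bibitem[Rip82]{Rip82}
E.~Rips.
\newblock Subgroups of small cancellation groups.
\newblock {\em Bull. London Math. Soc.}, 14(1):45--47, 1982.

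\bibitem[Sag95]{Sag95}
M.~Sageev.
\newblock Ends of group pairs and non-positively curved cube complexes.
\newblock {\em Proc. London Math. Soc. (3)}, 71(3):585--617, 1995.

\bibitem[Ser80]{Ser80}
J.-P. Serre.
\newblock {\em Trees}.
\newblock Springer, Berlin, 1980.

\bibitem[Soa87]{Soa87}
R.~Soare.
\newblock {\em Recursively enumerable sets and degrees}.
\newblock Springer, Berlin, 1987.

\bibitem[Sta09]{Sta09}
Y.~Stalder.
\newblock Fixed point properties in the space of marked groups.
\newblock In {\em Limits of graphs in group theory and computer science}, pages 171--182. EPFL Press, 2009.

\bibitem[Tou18]{Tou18}
N.~Touikan.
\newblock Detecting geometric splittings in finitely presented groups.
\newblock {\em Trans. Amer. Math. Soc.}, 370(8):5635--5704, 2018.

\bibitem[Wis04]{Wis04}
D.~Wise.
\newblock Cubulating small cancellation groups.
\newblock {\em Geom. Funct. Anal.}, 14(1):150--214, 2004.

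\end{thebibliography}
}

\end{document}
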